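\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\title[Abstract Actions of the Affine Group]{Abstract Actions of the Affine Group and a Characterization of Affine $n$-Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\name}[1]{\textsc{#1\/}}
\newcommand{\kk}{{\Bbbk}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\Fp}{{\mathbb F}_{p}}
\newcommand{\Fpbar}{\overline{\mathbb F}_{p}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\An}{{\mathbb A}^{n}}
\newcommand{\Ga}{{\mathbb G}_{a}}
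\newcommand{\OOO}{\mathcal O}
\newcommand{\NNN}{\mathcal N}
\newcommand{\be}{\begin{enumerate}}
\newcommand{\ee}{\end{enumerate}}
\newcommand{\ps}{\par\smallskip}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\id}{id}
\renewcommand{\subset}{\subseteq}
\renewcommand{\supset}{\supseteq}
\renewcommand{\phi}{\varphi}

\begin{document}

\begin{abstract}
Let $X$ be a connected quasi-affine variety over an algebraically closed field $\kk$ of any characteristic, and let $n\geq 1$. We prove that $X\simeq\An$ as soon as the abstract group $\Aut(X)$ contains a copy of the affine group $\Aff_n(K)$ whose translation subgroup is its own centralizer. Here $K$ is any field which is not algebraic over a finite field, and for every other field the statement is false.

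In particular, for all $n\geq 1$ and all $\kk\not\simeq\Fpbar$, countable or not, the abstract group $\Aut(\An)$ determines $\An$ among connected quasi-affine varieties. For $n\geq 3$ this also holds over $\Fpbar$, and one first-order sentence about $\Aut(X)$, the same in all characteristics, decides whether $X\simeq\An$.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction and main results}

We work over an algebraically closed field $\kk$ of arbitrary characteristic and cardinality. Varieties are reduced, but may be reducible. The automorphism group $\Aut(X)$ is regarded as an abstract group, and $n\geq 1$.

In characteristic zero, \name{Kraft} proved that a connected affine variety $X$ is isomorphic to $\An$ whenever $\Aut(X)$ and $\Aut(\An)$ are isomorphic as ind-groups \cite[Theorem~1.1]{Kr17}. Abstract isomorphisms were treated by \name{Kraft}, \name{Regeta} and \name{van Santen} over $\mathbb C$, under additional assumptions on $X$ \cite{KRS21}, and then by \name{Cantat}, \name{Regeta} and \name{Xie} for all connected affine varieties over an \emph{uncountable} field $\kk$ \cite[Theorem~A]{CRX23}. The latter authors raise the problem of weakening this hypothesis, which is their source of algebraic families of automorphisms. The recent characterization of $\An$ among quasi-affine varieties in \cite{CKRS26} starts from a connected solvable subgroup, so there such families are given in advance.

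Our first main result needs neither an uncountable field nor an isomorphism of automorphism groups. It only asks for a copy of the affine group $\Aff_n(K)=\GL_n(K)\ltimes K^n$ of some field $K$.

\begin{thm}\label{thm1}
Let $X$ be a connected quasi-affine variety, let $K$ be a field which is not algebraic over a finite field, and let $\phi\colon\Aff_n(K)\to\Aut(X)$ be an injective homomorphism of abstract groups. Assume that $\phi(K^n)$ is its own centralizer in $\Aut(X)$. Then there are isomorphisms $K\simeq\kk$ of fields and $X\simeq\An$ of varieties which transform $\phi$ into the standard action.
\end{thm}

The examples $\An\times\A^1$, $\An\sqcup\{\text{point}\}$ and $\mathbb P^n$ show that the conditions on the centralizer and on $X$ are needed. The condition on $K$ is optimal, too.

\begin{prop}\label{sharp.prop}
For every field $K$ which is algebraic over $\Fp$ and for every $n$, the statement of Theorem~\ref{thm1} fails over a suitable $\kk$. If $K$ is infinite and $\kk=\Fpbar$, then there is an embedding $\Aff_n(K)\to\Aut(\A^{2n})$ which maps $K^n$ onto the group of all translations.
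\end{prop}

The case $K=\kk$ of Theorem~\ref{thm1} covers all base fields other than the fields $\Fpbar$, including the line and the plane in every characteristic. For $n\geq 3$ a further argument removes this exception.

\begin{thm}\label{thm2}
Let $X$ be a connected quasi-affine variety, and assume that $\kk\not\simeq\Fpbar$ for all $p$, or that $n\geq 3$. If the abstract groups $\Aut(X)$ and $\Aut(\An)$ are isomorphic, then so are the varieties $X$ and $\An$.
\end{thm}

In most cases it suffices to know that $\Aut(X)$ satisfies one sentence of the first-order language of groups. For homeomorphism groups of compact manifolds a result of this kind is due to \name{Kim}, \name{Koberda} and \name{de la Nuez Gonz\'alez} \cite{KKN23}.

\begin{thm}\label{thm3}
For every $n$ there is a sentence $\Phi_n$ in the language of groups, independent of $\kk$, with the following property. In each of the cases
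\be
\item $n\geq 3$ and $\kk$ arbitrary,
\item $n=2$ and $\kk\not\simeq\Fpbar$ for all $p$,
\item $n=1$ and $\Char\kk=0$,
\ee
a connected quasi-affine variety $X$ is isomorphic to $\An$ if and only if $\Aut(X)$ satisfies $\Phi_n$.
\end{thm}

We do not know whether Theorem~\ref{thm2} holds for $\kk=\Fpbar$ and $n\leq 2$, nor whether Theorem~\ref{thm3} holds in the cases not listed.

The main difficulty is to produce one action of $\Ga$ from abstract data. In section~\ref{deg.sec} we prove two estimates for the degrees of commuting automorphisms. Together they show that $\phi(K^n)$ contains very many elements of small degree. In characteristic zero a linear dependence argument due to \name{Urech} \cite{Ur18} then implies that these elements are unipotent. In characteristic $p$ they have finite order, and we approximate large finite groups of them by algebraic groups over the function field (sections~\ref{unip.sec} and~\ref{p.sec}). Once a $\Ga$-action is found, we use its modifications, as in \cite{Kr17}, to show that $\phi(K^n)$ is transitive.

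%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Notation and preliminary results}\label{not.sec}

We put $g^*h:=h\circ g$ and denote by $C(S)$ the centralizer of a subset $S\subset\Aut(X)$. Commutative subgroups of $\Aut(X)$ are often written additively.

Let $X$ be quasi-affine. Then $X$ is open in $\Spec\OOO(X)$, and $\OOO(X_f)=\OOO(X)_f$ for $f\in\OOO(X)$. A \emph{sheet} of $X$ is a connected component of its smooth locus. The finitely many sheets are open and irreducible, they are permuted by $\Aut(X)$, and their union is dense. If $\lambda$ is a $\Ga$-action on $X$ and $h\in\OOO(X)$ is invariant, then $(h\cdot\lambda)(s)z:=\lambda(h(z)s)z$ is again a $\Ga$-action, called a \emph{modification} of $\lambda$ (cf.\ \cite{Kr17}).

\ps
\emph{From now on $Z$ denotes a smooth irreducible quasi-affine variety of dimension $d\geq 1$, and $F:=\kk(Z)$.} In the applications $Z$ is a sheet of $X$. We fix a normal projective variety $\bar Z$ containing $Z$ as an open set, and an effective very ample divisor $L$ on $\bar Z$ whose support contains $\bar Z\setminus Z$. The spaces
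$$
\OOO_N:=\OOO(Z)\cap H^0(\bar Z,NL)
$$
form an exhaustive algebra filtration of $\OOO(Z)$, and $\dim\OOO_N=O(N^d)$. Replacing $L$ by a multiple we assume that there are $f_1,\ldots,f_l\in\OOO_1$ such that the $Z_{f_i}$ form an affine covering of $Z$ and $\kk[\OOO_1]_{f_i}=\OOO(Z_{f_i})$.

By a \emph{polarization} we mean a nef and big $\RR$-Cartier class on a normal projective model of $F$, identified with its pull-backs to higher models. Any $d$ polarizations have a positive intersection number, and $\Aut(Z)$ acts by pull-back, preserving these numbers. We write $P\leq Q$ if $(Q-P)\cdot R_1\cdots R_{d-1}\geq 0$ for all polarizations $R_i$. The following inequalities hold in every characteristic, see \cite[Theorem~2.2.15 and section~1.6]{La04}, \cite{Cu15} and \cite{Da20}.

\begin{prop}\label{Siu.prop}
Let $P,Q$ be polarizations.
\be
\item {\rm(\name{Siu})} We have $P\leq d\,\dfrac{P\cdot Q^{d-1}}{Q^d}\,Q$.
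\item {\rm(\name{Khovanskii-Teissier})} The sequence $j\mapsto P^j\cdot Q^{d-j}$ is log-concave.
\ee
\end{prop}

For $g\in\Aut(Z)$ we set $\deg g:=d\,(g^*L\cdot L^{d-1})$, and $\deg S:=\max_{g\in S}\deg g$ for a finite set $S$. Then
\begin{equation}\label{deg.eq}
g^*L\leq(\deg g)L,\qquad \deg(gg')\leq\deg g\cdot\deg g',\qquad g^*\OOO_N\subset\OOO_{N\deg g}.
\end{equation}
The first two assertions follow from \name{Siu}'s inequality. For the third one, note that for $h\in\OOO_N$ the polar divisor of $g^*h$ on $\bar Z$ lies in the support of $L$ and has degree at most $N\deg g$. The limit
$$
\ell(g):=\lim_{m\to\infty}\tfrac1m\log\deg g^m\geq 0
$$
is the logarithm of the first dynamical degree. It is invariant under conjugation, $\ell(g^m)=m\ell(g)$ for $m\geq 0$, and $\ell(gg')\leq\ell(g)+\ell(g')$ if $g$ and $g'$ commute. We put $\|g\|:=\ell(g)+\ell(g^{-1})$.

The next result is \cite[section~10.2, Theorem~1]{BLR90}, combined with the fact that its hypothesis is preserved by separable field extensions \cite[Proposition~B.3.2]{CGP15}.

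\begin{prop}\label{wound.prop}
Let $F_0$ be the field of fractions of an excellent discrete valuation ring, with valuation $\nu$. Let $H$ be a smooth commutative unipotent $F_0$-group which has no subgroup isomorphic to $\Ga$. Then $H(F_0)$ is bounded, i.e.\ for every $u\in\OOO(H)$ the function $\nu\circ u$ is bounded below on $H(F_0)$.
\end{prop}

Finally, we need an \'etale version of an argument of \name{Mann} and \name{Su} \cite{MS63}.

\begin{lem}\label{char.lem}
If $\Aut(Z)$ contains an infinite commutative group $V$ of prime exponent $p$, then $\Char\kk=p$.
\end{lem}
\begin{proof}
Assume that $\Char\kk\neq p$. A finite subgroup of $V$ fixing a point acts faithfully on the tangent space, so all stabilizers have order $\leq p^d$. Choose a stabilizer of maximal order, and let $Y\subset Z$ be its fixed point set. A complement of this stabilizer in $V$ acts freely on $Y$, and a subgroup of finite index acts trivially on the finite \'etale cohomology groups $H^j(Y,\Fp)$. For $\Gamma\simeq(\ZZ/p)^r$ in this subgroup we have the spectral sequence
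$$
E_2^{i,j}=H^i(\Gamma,H^j(Y,\Fp))\Longrightarrow H^{i+j}(Y/\Gamma,\Fp).
$$
Its abutment vanishes in degree $m:=2d+1$, so $\dim E_2^{m,0}\leq\sum_{j\geq 1}\dim E_2^{m-j-1,j}$. Since $\dim H^i(\Gamma,\Fp)=\binom{r+i-1}{i}$, this is false for large $r$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Degrees of commuting automorphisms}\label{deg.sec}

The use of \name{Siu}'s inequality for degree estimates follows \name{Dang} \cite{Da20} and \name{Xie} \cite{Xi24}. Both results of this section rest on the observation that any finite family of polarizations is controlled by $d$ of its members.

\begin{lem}\label{max.lem}
Every finite nonempty family of polarizations has members $P_1,\ldots,P_d$, not necessarily distinct, such that $P\leq d^d(P_1+\cdots+P_d)$ for all members $P$.
\end{lem}
\begin{proof}
Choose the $P_i$ such that $\mu:=P_1\cdots P_d$ is maximal, and let $Q$ be their sum. Then $Q^d\geq\mu$ and $P\cdot Q^{d-1}\leq d^{d-1}\mu$. Now apply \name{Siu}'s inequality.
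\end{proof}

For the iterates of a single rational map, \name{Hu} recently showed that subexponential degree growth is polynomial, with a universal exponent \cite{Hu26}. We need a bound for several maps which is uniform in the maps and in their number.

\begin{prop}\label{growth.prop}
There is a constant $\kappa$, depending only on $d$, with the following property. If $S\subset\Aut(Z)$ is a finite set of commuting elements such that $\id\in S$ and $\ell(s)=0$ for all $s\in S$, then $\deg S^m\leq(2m\deg S)^{\kappa}$ for all $m\geq 1$.
\end{prop}
\begin{proof}
We write $\preceq$ for an inequality which holds up to a factor depending only on $d$.

(a) \emph{There is a polarization $Q$ such that $s^*Q\leq 3Q$ for all $s\in S$.} Let $S=\{s_1,\ldots,s_r\}$, put $s^\alpha:=\prod s_i^{\alpha_i}$ for $\alpha\in\NN^r$, and set $Q:=\sum_{|\alpha|<N}2^{-|\alpha|}(s^\alpha)^*L$. By \eqref{deg.eq},
$$
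s_i^*Q\leq 2Q+2^{1-N}\Bigl(\sum_{|\alpha|=N}\deg s^\alpha\Bigr)L.
$$
The sum in brackets grows subexponentially in $N$, and $L\leq Q$. So a large $N$ will do.

\ps
(b) For $j\geq 0$ let $P_j$ be the sum of $d$ members of the family $(a^*L)_{a\in S^j}$ given by Lemma~\ref{max.lem}. Then $P_j\preceq P_{j+1}$ and $s^*P_j\preceq P_{j+1}$ for $s\in S$. We claim that
\[\tag{$*$}
P_{i+1}^{\,i}\cdot Q^{d-i}\preceq P_i^{\,i}\cdot Q^{d-i}\quad\text{for }i=0,\ldots,d.
\]
This is trivial for $i=0$. Assume that it holds for some $i<d$. Both (a) and $(*)$ are unaffected by scaling $Q$, so we can assume that
$$
P_{i+1}^{\,i}\cdot Q^{d-i}=P_{i+1}^{\,i+1}\cdot Q^{d-i-1}=:\mu.
$$
By log-concavity, $P_{i+1}^{\,j}\cdot Q^{d-j}\leq\mu$ for all $j$. Put $R:=P_{i+1}+Q$ and $R_0:=P_i+Q$. Then $R^d\leq 2^d\mu\preceq R_0^d$ by $(*)$. Since $R_0\preceq R$ we get $R\cdot R_0^{d-1}\preceq R_0^d$, and \name{Siu}'s inequality gives $R\preceq R_0$. Hence $s^*R\preceq s^*R_0\preceq R$ for $s\in S$. For $a\in S^{i+1}$ this yields $s^*a^*L\preceq s^*R\preceq R$, and so $P_{i+2}\preceq R$. It follows that $P_{i+2}^{\,i+1}\cdot Q^{d-i-1}\preceq R^d\preceq\mu$, which is $(*)$ for $i+1$.

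\ps
(c) For $i=d$ we obtain $P_{d+1}^d\preceq P_d^d$. As before, this implies $P_{d+1}\preceq P_d$, and so $\deg S^{d+1}\leq c\deg S^d$ where $c$ depends only on $d$. Applying this to the sets $S^j$ we see that the nondecreasing function $D(m):=\deg S^m$ satisfies $D((d+1)j)\leq c\,D(dj)$ for all $j\geq1$. With $j=\lceil m/(d+1)\rceil$ we get
$$
D(m)\leq c\,D\bigl(\bigl\lfloor\tfrac{2d+1}{2d+2}\,m\bigr\rfloor\bigr)\quad\text{for }m\geq m_0:=2d(d+1).
$$
Since $D(m_0)\leq(\deg S)^{m_0}$, the proposition follows by iteration.
\end{proof}

\begin{cor}\label{words.cor}
Let $A\subset\Aut(Z)$ be a commutative subgroup on which $\ell$ vanishes, let $g\in\Aut(Z)$ normalize $A$, and let $S_0\subset A$ be finite. Then the elements $\sum_{0\leq i<m}g^is_ig^{-i}$ with $s_i\in S_0$ have degree at most $\exp(\kappa\|g\|m+o(m))$.
\end{cor}
\begin{proof}
Apply the proposition to $S:=\{\id\}\cup\bigcup_{0\leq i<m}g^iS_0g^{-i}$, which has degree at most $\exp(\|g\|m+o(m))$.
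\end{proof}

The next result allows us to make $\|g\|$ small. It is modeled on the rank bound of \name{Dinh} and \name{Sibony} for commutative groups of automorphisms of compact K\"ahler manifolds \cite{DS04}.

\begin{prop}\label{small.prop}
Let $\rho\colon\ZZ^{d+1}\to\Aut(Z)$ be a homomorphism and let $\varepsilon>0$. Then there is a nonzero $a\in\ZZ^{d+1}$ such that $\|\rho(a)\|<\varepsilon$.
\end{prop}
\begin{proof}
The function $\ell\circ\rho$ extends to a continuous, subadditive and positively homogeneous function on $\RR^{d+1}$, again denoted by $\ell$. We claim that among any $d+1$ vectors $a_0,\ldots,a_d$ there are $a_i,a_j$ with $i\neq j$ and $\ell(a_i+a_j)=\ell(a_i)+\ell(a_j)$.

By homogeneity and continuity we can assume that the $a_i$ are integral. Put $g_i:=\rho(a_i)$ and $P_i:=(g_i^m)^*L/\deg g_i^m$. By Lemma~\ref{max.lem} there is an $i$ such that $P_i\leq d^{d+1}\sum_{j\neq i}P_j$. Pulling back by $g_i^m$ and intersecting with $L^{d-1}$ we find
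$$
\frac{\deg g_i^{2m}}{\deg g_i^m}\leq d^{d+1}\sum_{j\neq i}\frac{\deg (g_ig_j)^m}{\deg g_j^m}.
$$
The same $i$ occurs for infinitely many $m$. Hence $\ell(a_i)\leq\ell(a_i+a_j)-\ell(a_j)$ for some $j\neq i$, which proves the claim.

Assume that the convex function $\ell$ is differentiable at $a$ and $b$, and that $\ell(a+b)=\ell(a)+\ell(b)$. Choose a linear form $\chi\leq\ell$ with $\chi(a+b)=\ell(a+b)$. It agrees with $\ell$ at $a$ and at $b$, and so it is the differential of $\ell$ at both points. Thus, by the claim, at most $d$ linear forms $\chi_1,\ldots,\chi_d$ occur as differentials of $\ell$. The points of differentiability are dense, and at each of them $\ell$ agrees with its differential. Hence $\ell\leq\max_i|\chi_i|$ everywhere. Since $\ZZ^{d+1}$ is not isomorphic to a discrete subgroup of $\RR^d$, there is an $a\neq 0$ in $\ZZ^{d+1}$ with $|\chi_i(a)|<\varepsilon/2$ for all $i$.
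\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Generically unipotent subgroups}\label{unip.sec}

\begin{defn}
A commutative subgroup $M\subset\Aut(Z)$ is \emph{generically unipotent} if, for every $h\in\OOO(Z)$, the $M$-orbit of $h$ spans a finite dimensional $F^M$-subspace of $F$ on which $M$ acts by unipotent operators.
\end{defn}

\begin{lem}\label{inv.lem}
Let $M\subset\Aut(Z)$ be generically unipotent.
\be
\item Every nonzero $M$-stable $\kk$-subspace of $\OOO(Z)$ contains a nonzero invariant, and $F^M$ is the field of fractions of $\OOO(Z)^M$.
\item If $\Char\kk=p$, then every commutative subgroup $M_1\subset\Aut(Z)$ of exponent $p$ which contains $M$ with finite index is generically unipotent.
\ee
\end{lem}
\begin{proof}
(1) Every $h\in\OOO(Z)$ is killed by a power of the augmentation ideal of the group algebra $\kk[M]$. This gives the first claim. For the second, apply the first one to the ideal of denominators of an element of $F^M$.

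(2) The extension $F^M/F^{M_1}$ is finite, an $M_1$-orbit is a finite union of $M$-orbits, and operators of order $p$ are unipotent.
\end{proof}

\begin{prop}\label{Ga.prop}
Let $Z$ be a sheet of a quasi-affine variety $X$, and let $A\subset\Aut(X)$ be a commutative subgroup which stabilizes $Z$. Assume that the image of $A$ in $\Aut(Z)$ contains an infinite generically unipotent subgroup $M$ such that $F^M=F^A$. Then there exist
\be
\item a nonzero $f\in\OOO(X)^A$ such that $X_f$ is affine and contained in $Z$, and
\item a nontrivial $\Ga$-action on $X$ which commutes with $A$, fixes $f$, and is trivial outside $X_f$.
\ee
\end{prop}
\begin{proof}
(a) Let $J\subset\OOO(X)$ be the radical ideal of the complement of $Z$ in $\Spec\OOO(X)$. It is nonzero and $A$-stable, it embeds into $\OOO(Z)$, and for $f\in J$ the open set $X_f$ is affine and contained in $Z$. So (1) follows from Lemma~\ref{inv.lem}(1).

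\ps
(b) Put $F_0:=F^A$, $R:=\OOO(X_f)$ and $B:=F_0R\subset F$. Let $W\subset R$ be a finite dimensional subspace which generates the algebra $R$, and let $E_0$ be the $\kk$-span of its $M$-translates. Then $E:=F_0E_0$ is finite dimensional over $F_0$ and generates $B$. The Zariski closure $H$ of $M$ in $\GL(E)$ is a smooth commutative unipotent $F_0$-group. It acts faithfully on $B$, and this action commutes with $A$, because $M$ is dense in $H$ and $A$ acts $F_0$-linearly.

We claim that $H$ contains $\Ga$. Assume not, and let $\nu$ be the valuation of one of the finitely many prime divisors of $\bar Z$ which do not meet $X_f$. The restriction of $\nu$ to $F_0$ is trivial or divisorial, and in the second case its valuation ring is essentially of finite type over $\kk$, hence excellent. By Proposition~\ref{wound.prop}, $\nu$ is bounded below on the matrix entries of the elements of $M$, and therefore on $E_0$. Thus the functions from $E_0$ have bounded poles on $\bar Z$, and so $\dim_\kk E_0<\infty$. The closure $H_0$ of $M$ in $\GL(E_0)$ is then a unipotent $\kk$-group of positive dimension, hence it contains $\Ga$. The kernel of $F_0\otimes_\kk E_0\to E$ is $M$-stable, so we get a homomorphism $(H_0)_{F_0}\to H$, and it is injective on $H_0(\kk)$. The image of $\Ga$ is a nontrivial quotient of $\Ga$, hence isomorphic to $\Ga$. This contradiction proves the claim.

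\ps
(c) We now have a nontrivial $F_0$-linear $\Ga$-action $h\mapsto\sum_iD_i(h)s^i$ on $B$ which commutes with $A$. These properties persist if we replace $s$ by $bs$ where $0\neq b\in R^A$. By Lemma~\ref{inv.lem}(1), $F_0$ is the field of fractions of $R^A$. So we can arrange that $D_i(W)\subset R$ for all $i$, and we obtain an action on $X_f$ which fixes $f$.

Choose a finitely generated subalgebra $R'\subset\OOO(X)$ containing $f$ such that $X$ is open in $\Spec R'$ and $R'_f=R$. Since $R'$ is reduced, the ideal $fR'$ embeds into $R$. After replacing $s$ by $f^Ns$ for large $N$, the $D_i$ with $i\geq1$ map a set of generators of $R'$ into $fR'$. Then the action extends to $\Spec R'$ by the identity on the zero set of $f$, and it stabilizes $X$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Large groups of exponent $p$}\label{p.sec}

In this section $\Char\kk=p>0$. If $g\in\Aut(Z)$ normalizes a commutative group of exponent $p$, then this group is a module over the Laurent polynomial ring $\Fp[\tau^{\pm1}]$, with $\tau$ acting as conjugation by $g$.

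\begin{prop}\label{model.prop}
Let $M\subset\Aut(Z)$ be a commutative subgroup of exponent $p$ which is normalized by $g\in\Aut(Z)$ and is a free $\Fp[\tau^{\pm1}]$-module of finite rank $r$. Then $M$ contains a generically unipotent submodule of rank at least $r-d(d+1)\kappa\|g\|/\log p$.
\end{prop}

The guiding principle is that a finite group which is very large compared with its degree is close to an algebraic group, cf.\ \name{Szab\'o} \cite{Sz96} and \name{Larsen-Pink} \cite{LP11}. We will construct this algebraic group on the orbit of the generic point.

Let $\Omega$ be an algebraic closure of $F$, and let $x\in Z(\Omega)$ be the generic point, so that $h(ax)=a^*h$ for $h\in\OOO(Z)$ and $a\in\Aut(Z)$.

\begin{defn}
A \emph{model of size $N$} is a subset $H\subset Z(\Omega)$ together with a commutative group law $*$ with neutral element $x$ such that $y^{*p}=x$ for all $y\in H$, and such that
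\be
\item $H$ is the zero set of a subset of $\Omega\otimes\OOO_N$;
\item for every $w\in\OOO_1$ the function $w(y*z)$ on $H\times H$ is the restriction of an element of $\Omega\otimes\OOO_N\otimes\OOO_N$.
\ee
An automorphism $a\in\Aut(Z)$ \emph{translates} a subgroup $G\subset H$ if $ax\in G$ and $ay=ax*y$ for all $y\in G$.
\end{defn}

Since $\OOO_1$ defines an embedding of $Z$, a model is an algebraic group over $\Omega$. By \name{B\'ezout}'s inequality \cite[Example~12.3.1]{Fu98}, applied to a linear section of $\bar Z$ embedded by $NL$, at most $N^dL^d$ of its components are not contained in the support of $L$.

\begin{lem}\label{meet.lem}
Let $(H_1,*_1)$ and $(H_2,*_2)$ be models of size $N$. Then
$$
H_1\wedge H_2:=\{y\in H_1\cap H_2\mid y*_1z=y*_2z\text{ for all }z\in H_1\cap H_2\}
$$
is a model of size $N$ and a closed subgroup of both $H_1$ and $H_2$. An automorphism which translates $H_1$ and $H_2$ also translates $H_1\wedge H_2$.
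\end{lem}
\begin{proof}
The set is cut out in $H_1\cap H_2$ by the equations $w(y*_1z)=w(y*_2z)$, $w\in\OOO_1$, which belong to $\Omega\otimes\OOO_N$ for fixed $z$. Let $y,y'\in H_1\wedge H_2$ and $z\in H_1\cap H_2$. Then $y*_1y'=y*_2y'$ and $y'*_1z=y'*_2z$ lie in $H_1\cap H_2$, and
$$
(y*_1y')*_1z=y*_1(y'*_1z)=y*_2(y'*_2z)=(y*_2y')*_2z.
$$
So the set is closed under multiplication, and it is a subgroup because $y^{*p}=x$. The last claim is clear.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{model.prop}]
Let $\Lambda_0$ be the $\Fp$-span of a basis of $M$. For a large integer $m$ put $\Lambda:=\bigoplus_{0\leq i<m}\tau^i\Lambda_0$. Set $N_0:=\max_{0\leq j\leq d+1}\deg g^j$ and $D:=N_0\deg\Lambda$. By Corollary~\ref{words.cor},
\[\tag{$*$}
D\leq\exp(\kappa\|g\|m+o(m)).
\]
The constants implied by $O(\cdot)$ below do not depend on $m$.

\ps
(a) \emph{A model for $\Lambda$.} Let $E\subset\OOO_D$ be the span of the $\Lambda$-translates of $\OOO_{N_0}$. Then $Z(\Omega)$ embeds $\Lambda$-equivariantly into $E^\vee:=\Hom_\kk(E,\Omega)$. Let $Y$ be its closure and $Y':=Y\setminus Z(\Omega)$. The variety $Y$ has degree at most $\delta:=D^dL^d$, and $Y'$ is its linear section $f_1=\cdots=f_l=0$. Hence both are zero sets of polynomials of degree $\leq\delta$.

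Let $R\subset\End(E^\vee)$ be the $\Omega$-algebra generated by $\Lambda$. It is commutative, and so $(ux)*(u'x):=uu'x$ defines a commutative algebra structure with unit $x$ on the linear subspace $Rx\subset E^\vee$. If $y=\sum_{a\in\Lambda}c_a\,ax$ belongs to $Y$, then $\sum c_a=y(1)=1$, and therefore $y^{*p}=\sum c_a^p\,x=x$. Define
$$
H:=\{y\in Y\cap Rx\mid y*(Y\cap Rx)\subset Y\text{ and }y*(Y'\cap Rx)\subset Y'\}.
$$
This set contains $\Lambda x$ and is closed under $*$, hence it is a group. It does not meet $Y'$, since $y\in H\cap Y'$ would give $x=y^{*(p-1)}*y\in Y'$. As $*$ is bilinear, $H$ is defined in $E^\vee$ by polynomials of degree $\leq\delta$, and $w(y*z)$ is given by an element of $\Omega\otimes E\otimes E$ for every $w\in E$. Thus $H$ is a model of size $D\delta=O(D^{d+1})$, and all elements of $\Lambda$ translate it.

\ps
(b) \emph{An invariant group.} Extend the automorphism $(g^{-1})^*$ of $F$ to an automorphism $\sigma$ of $\Omega$. It acts on $Z(\Omega)$, commuting with $\Aut(Z)$. The homeomorphism $\gamma:=g\circ\sigma$ of $Z(\Omega)$ fixes $x$, and $\gamma a\gamma^{-1}=gag^{-1}$ for $a\in\Aut(Z)$. For $0\leq j\leq d+1$ we have $(g^j)^*\OOO_1\subset E$. So it follows from (a) and \eqref{deg.eq} that $\gamma^jH$, with the transported group law, is a model of size $O(D^{d+1})$. It is translated by $\tau^j\Lambda$.

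Define $G_0:=H$ and $G_{j+1}:=G_j\wedge\gamma G_j$ for $0\leq j\leq d$. Since $\gamma$ commutes with $\wedge$, the group $G_j$ is obtained from $H,\gamma H,\ldots,\gamma^jH$ by repeated use of $\wedge$. By Lemma~\ref{meet.lem} it is a model of size $O(D^{d+1})$. There is a $j\leq d$ such that $\dim G_{j+1}=\dim G_j$. For this $j$ the identity components of $G_j$, $G_{j+1}$ and $\gamma G_j$ coincide, as groups. In other words, $\gamma$ induces an automorphism of the abstract group $G:=G_j^\circ$. Hence
$$
M':=\{a\in M\mid a\text{ translates }G\}
$$
is a submodule of $M$.

\ps
(c) \emph{The rank of $M'$.} The group $\Lambda':=\bigoplus_{d\leq i<m}\tau^i\Lambda_0$ is contained in $\Lambda,\tau\Lambda,\ldots,\tau^d\Lambda$, and so it translates $G_j$. The kernel of the homomorphism $\Lambda'\to G_j/G$, $a\mapsto ax$, is $\Lambda'\cap M'$. The points $ax$ are generic over $\kk$, so they do not lie in the support of $L$. Therefore
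$$
[\Lambda':\Lambda'\cap M']=O(D^{d(d+1)}).
$$
If $M/M'$ has rank $s$, then $s$ of the basis elements of $M$ are independent modulo $M'$, and so this index is at least $p^{s(m-d)}$. Since $s$ is an integer, $(*)$ shows that $s\leq d(d+1)\kappa\|g\|/\log p$ for large $m$.

\ps
(d) \emph{$M'$ is generically unipotent.} For $h\in\OOO(Z)$ the function $h(y*z)$ belongs to $\OOO(G)\otimes_\Omega\OOO(G)$. Hence the matrix with entries $b^*a^*h=h(ax*bx)\in F$, where $a,b\in M'$, has finite rank. By \name{Artin}'s lemma from Galois theory, elements $h_i\in F$ which are linearly independent over $F^{M'}$ give rows $(b^*h_i)_{b\in M'}$ which are linearly independent over $F$. So the $a^*h$ span a finite dimensional $F^{M'}$-space. The action of $M'$ on it is unipotent, because $M$ has exponent $p$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Subgroups of translation type}\label{trans.sec}

In this section $X$ is a connected quasi-affine variety. We deduce Theorem~\ref{thm1} from a statement which involves only the translations and the scalars.

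\begin{defn}
A subgroup $V\subset\Aut(X)$ is of \emph{translation type} if it is infinite, $V=C(V)$, and its normalizer $\NNN$ acts transitively on $V\setminus\{\id\}$ by conjugation.
\end{defn}

\begin{lem}\label{irred.lem}
Let $V$ be of translation type. A nontrivial subgroup $V'\subset V$ which is normalized by a subgroup of finite index of $\NNN$ is equal to $V$. In particular, $V$ stabilizes every sheet of $X$, and acts on it either trivially or faithfully.
\end{lem}
\begin{proof}
The finitely many $\NNN$-conjugates of $V'$ cover $V$. By \name{Neumann}'s lemma \cite{Ne54} one of them, and hence each of them, has finite index. Their intersection is then nontrivial and $\NNN$-stable, so it is $V$. For the last claim apply this to the stabilizer of a sheet and to the kernel of the action on it.
\end{proof}

\begin{prop}\label{geom.prop}
Let $V\subset\Aut(X)$ be of translation type, acting faithfully on the sheet $Z$. Assume that $V\subset\Aut(Z)$ is a directed union of generically unipotent subgroups $M$ such that $F^M$ is algebraically closed in $F$. Then there is an isomorphism $X\simeq\A^d$ which transforms $V$ into the group of all translations.
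\end{prop}
\begin{proof}
Choose $M$ in the family such that $F^M$ has minimal transcendence degree. Then all larger members have the same invariant field, and so $F^M=F^V$. This field is different from $F$ and algebraically closed in $F$, so $M$ is infinite. Proposition~\ref{Ga.prop} gives an invariant $f$ and a $\Ga$-action $\lambda$ which commutes with $V$. Since $V=C(V)$, the image of $\lambda$ lies in $V$.

We claim that every $h\in\OOO(X)^V$ is constant on $Z$. Otherwise, choose distinct values $c_1,\ldots,c_r$ of $h$ on $Z$. The modification of $\lambda$ by $\prod_i(h-c_i)$ commutes with $V$, so its image lies in $V$. It is nontrivial on $Z$ and fixes the $r$ disjoint hypersurfaces $h=c_i$ of $Z$ pointwise. Hence $V$ contains a nontrivial element whose fixed point set has at least $r$ irreducible components. This is impossible for large $r$, because all nontrivial elements of $V$ are conjugate.

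In particular, $f$ is a nonzero constant on $Z$ and vanishes outside $Z$. As $X$ is connected, we get $X=Z=X_f$. So $X$ is affine, and $F^M=\kk$ by Lemma~\ref{inv.lem}(1). Hence $\OOO(X)$ is generated by a finite dimensional $M$-stable subspace $E$. The closure $H$ of $M$ in $\GL(E)$ is a commutative unipotent group acting on $X$. It commutes with $V$, and so $H\subset V$. The ideal of a closed $H$-orbit contains no nonzero $M$-invariant, so it is zero by Lemma~\ref{inv.lem}(1). Thus $H$ is transitive. Since $V$ is commutative, $V=H$. The scheme-theoretic stabilizer of a point acts trivially on $X$, hence is trivial, and so $X\simeq H$.

Finally, $H$ is connected, commutative and unipotent. In characteristic $p$ it has exponent $p$, since its nontrivial elements all have the same order. Hence $H\simeq\Ga^d$, see \cite[Chapter~VII, \S2]{Se88}.
\end{proof}

\begin{thm}\label{gen.thm}
Let $V\subset\Aut(X)$ be of translation type. Assume that $V$ is a vector space over a field $K$ which is not algebraic over a finite field, and that there is a homomorphism $K^*\to\Aut(X)$ such that $K^*$ acts on $V$ by conjugation as scalar multiplication. Then there is an isomorphism $X\simeq\A^d$ which transforms $V$ into the group of all translations.
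\end{thm}
\begin{proof}
By Lemma~\ref{irred.lem}, $V$ acts faithfully on some sheet $Z$. The stabilizer $T\subset K^*$ of $Z$ has finite index. We first construct a subring $R\subset K$ such that all finitely generated $R$-submodules of $V$ are generically unipotent.

\ps
(a) Let $\Char K=0$. Every $v\in V$ is conjugate in $\Aut(Z)$ to $Nv$ for all positive integers $N\in T$, and so $\ell(v)=0$. The group $T\cap\QQ_{>0}$ is free of infinite rank. By Proposition~\ref{small.prop} it contains an element $g\neq1$ with $d\kappa\|g\|<\log2$. The $2^m$ rational numbers $q=\sum_{0\leq i<m}\epsilon_ig^i$, $\epsilon_i\in\{0,1\}$, are distinct, by the rational root theorem.

Fix $v\in V$ and $h\in\OOO(Z)$. By Corollary~\ref{words.cor} and \eqref{deg.eq} the functions $(qv)^*h$ lie in a space of dimension at most $\exp(d\kappa\|g\|m+o(m))$. So they are linearly dependent for large $m$. All the $qv$ are distinct multiples of $u:=\frac1Nv$ for a common denominator $N$, unless $v=0$. Hence $h$ is killed by a nonzero polynomial in $u^*$. Thus $v^*$ is locally finite on $\OOO(X)|_Z$ and on $\OOO(Z)$ (cf.\ \cite{Ur18}).

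The generalized eigenspaces of $v^*$ define a grading of $\OOO(Z)$. Let $\Sigma\subset\kk^*$ be the group generated by the eigenvalues. Choose a finitely generated graded subalgebra with field of fractions $F$. Every homogeneous element of $\OOO(Z)$ is a quotient of two homogeneous elements of this subalgebra, and so $\Sigma$ is finitely generated. Moreover, $\Sigma=\Sigma^N$ for all positive integers $N\in T$, and every positive integer has a power in $T$. Hence $\Sigma$ is divisible, and so it is trivial. Thus $v^*$ is locally unipotent, and we can take $R:=\ZZ$.

\ps
(b) Let $\Char K=p$. Then $\Char\kk=p$ by Lemma~\ref{char.lem}. The field $K$ contains a rational function field over $\Fp$, so $T$ contains a free abelian group of infinite rank. By Proposition~\ref{small.prop} there is a $g\in T$ of infinite order with $d(d+1)\kappa\|g\|<\log p$. It is transcendental over $\Fp$, and we set $R:=\Fp[g^{\pm1}]$. A finitely generated $R$-submodule $M\subset V$ is free. By Proposition~\ref{model.prop} it contains a generically unipotent submodule of the same rank, hence of finite index. So $M$ is generically unipotent, by Lemma~\ref{inv.lem}(2).

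\ps
(c) In both cases let $M\subset V$ be a finitely generated $R$-submodule, and let $F_1$ be the algebraic closure of $F^M$ in $F$. It is finite over $F^M$, and so the kernel of the action of $M$ on $F_1$ is a submodule of finite index. This kernel contains $tM$ for some nonzero $t\in R$. Replacing $t$ by a power we can assume that $t\in T$. Since $tM$ has finite index in $M$ we get $F^{tM}=F_1$. But $tM$ is conjugate to $M$ in $\Aut(Z)$, and so $F^M$ is algebraically closed in $F$, too. Now Proposition~\ref{geom.prop} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
The group $V:=\phi(K^n)$ is of translation type. By Theorem~\ref{gen.thm} we can assume that $X=\Ga^d$ and that $V$ is the group of translations. A scalar $t\neq1$ of $\GL_n(K)$ has a unique fixed point in $X$, because $t-1$ is bijective on $V$. This point is fixed by $\GL_n(K)$, and we take it as the origin. Then $X=K^n$ as a $\GL_n(K)$-module, and $\GL_n(K)$ acts by automorphisms of the algebraic group $X$. Taking sums we see that the whole ring $\Mat_n(K)$ acts by algebraic endomorphisms. Using the matrix units we get $X=Y^n$, where $Y\simeq\Ga^e$ is an algebraic group with underlying group $K$, on which $K$ acts by algebraic endomorphisms. It remains to show that $e=1$. Indeed, then $K^*\subset\Aut(\Ga)=\kk^*$ is transitive on $\kk\setminus\{0\}$, and so $K=\kk$.

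Every additive map $Y\to Y$ commuting with $K$ belongs to $K$. We claim that $K^*$ contains a nontrivial torus $S$ acting algebraically on $Y$. In characteristic zero take the scalars $\kk^*$. In characteristic $p$, Proposition~\ref{small.prop} for $Z=\A^e\subset\mathbb P^e$ gives a $g\in K^*$ of infinite order with $e\,\ell(g)<\log p$. The additive polynomials of degree $\leq N$ form a space of dimension at most $e(1+\log_pN)$. Hence, for each coordinate $y$ and large $m$, the additive polynomials $y,g^*y,\ldots,(g^m)^*y$ are linearly dependent. So $g$ generates a dense subgroup of a commutative linear algebraic group acting on $Y$. This group acts by additive maps commuting with $K$, and it contains a nontrivial torus because $g$ has infinite order. This proves the claim.

The irreducible set $S-1\subset K=Y$ generates, in finitely many steps, a closed connected subgroup $Y_1\neq0$. A sum $c_1Y_1+\cdots+c_rY_1$ of maximal dimension, $c_i\in K$, contains all $cY_1$, so it is equal to $Y$. Thus there is a surjective morphism of the form
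$$
\mu\colon S^N\to Y,\quad(s_1,\ldots,s_N)\mapsto\sum_jc_j(s_j-1),\quad c_j\in K.
$$
A common eigenvector of $K$ in the tangent space $T_0Y$ defines a ring homomorphism $\chi\colon K\to\kk$. It is injective, and it is algebraic on $S$. So $\chi\circ\mu\colon S^N\to\A^1$ is a morphism with the same fibers as $\mu$, and therefore $e=1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{First-order sentences}\label{fo.sec}

Let $A$ be a nontrivial commutative subgroup of some group. A commutative subgroup $T$ is a \emph{group of scalars for $A$} if it normalizes $A$, acts faithfully on $A$ by conjugation, and $T\cup\{0\}\subset\End(A)$ is closed under subtraction. Then $T\cup\{0\}$ is a field, and $A$ is a vector space over it.

Consider the following conditions on a group. All sets which occur are defined by first-order formulas in finitely many parameters.
\be
\item[(S1)] There are elements $s,\pi$ and $v\neq\id$ with the following properties. Put $T:=C(s,\pi)$ and $G:=C(T)$, and let $V$ consist of $\id$ and the $G$-conjugates of $v$. Then $V=C(V)$, the group $T$ is a group of scalars for $V$, and the map $t\mapsto t^6$ of $T$ is surjective, but not injective.
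\item[(S2)] The group contains both $(\ZZ/2)^n$ and $(\ZZ/3)^n$, but it does not contain both $(\ZZ/2)^{n+1}$ and $(\ZZ/3)^{n+1}$.
\item[(S3)] There are commuting elements $a_1=v,a_2,\ldots,a_n$ such that $A:=C(a_1,\ldots,a_n)$ is commutative. Moreover, there are $2n-1$ elements whose centralizer $T_1$ lies in $G$, is a group of scalars for $A$, and gives the same set of conjugates of $v$ as $T$.
\item[(S4)] There are elements $t_0\in T_1$ and $u$ such that $t_0\Sigma\subsetneq\Sigma$, where $\Sigma$ is the set of those $t\in T_1$ for which $tu$ commutes with a nontrivial element of $A$.
\item[(S5)] There is a $g\in C(T_1)$ normalizing $A$, inducing $\tau\in\End(A)$, such that $\tau-1$ is injective, and such that some $a_0\in A\setminus(\tau-1)A$ is the commutator of an element of $A$ and an element of $V$.
\ee
Let $\Phi_1$ be the sentence expressing (S1) and (S2). For $\Phi_2$ we add (S3) and (S4), and for $\Phi_n$, $n\geq3$, we add (S3) and (S5).

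\begin{lem}\label{sat.lem}
The group $\Aut(\A^d)$ satisfies {\rm(S2)} if and only if $d=n$. The group $\Aut(\An)$ satisfies $\Phi_n$, provided that $\kk\not\simeq\Fpbar$ in case $n=2$.
\end{lem}
\begin{proof}
For every prime $l$ the group $(\ZZ/l)^d$ acts faithfully on $\A^d$. If $l\neq\Char\kk$, then a finite $l$-group acting faithfully on $\A^d$ has a fixed point \cite[Theorem~1.2]{Se09}, and so it embeds into $\GL_d(\kk)$. This proves the first claim.

Fix $\zeta\in\kk\setminus\{0,1\}$. Let $s_i$ multiply the coordinate $x_i$ by $\zeta$, let $v_i$ add $1$ to $x_i$, and let $\pi$ permute the coordinates cyclically. An automorphism commuting with $s_i$ stabilizes the hyperplane $x_i=0$, so it multiplies $x_i$ by a constant. Hence $T=C(s_1,\pi)$ is the group of scalar matrices and $G=\GL_n(\kk)$. For $v:=v_1$, the set $V$ is the group of translations. This gives (S1).

For $P\in\kk[x_2,\ldots,x_n]$ let $[P]$ be the automorphism $(x_1+P,x_2,\ldots,x_n)$, and put $a_i:=[x_i]$ for $i\geq2$. An automorphism commuting with $a_1=[1]$ and $a_i$ stabilizes the fixed point sets $x_i=0$ of $[x_i]$ and $x_i=1$ of $[x_i-1]$, so it fixes the function $x_i$. It follows that $A$ is the group of all $[P]$. The centralizer of $s_1,\ldots,s_n,v_2,\ldots,v_n$ is $T_1=\{\diag(\mu,1,\ldots,1)\mid\mu\in\kk^*\}$, and (S3) holds.

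For $n=2$ choose $\zeta$ of infinite order, $t_0:=\diag(\zeta,1)$ and $u:=\diag(1,\zeta)$. The matrix $\diag(\mu,\zeta)$ commutes with $[P]$ if and only if $P(\zeta x_2)=\mu P(x_2)$. So $\Sigma=\{t_0^j\mid j\geq0\}$, and (S4) holds.

For $n\geq3$ define $g$ by $g^{-1}=(\zeta^{-1}x_1,x_3,x_2+x_3^2,x_4,\ldots,x_n)$. Then $\tau[P]=[\zeta\,\theta(P)]$ where $\theta:=(g^{-1})^*$. The functions $y_i:=\theta^i(x_2)$, $i\in\ZZ$, generate $\kk[x_2,x_3]$, with defining relations $y_i^2=y_{i+1}-y_{i-1}$. The leading terms $y_i^2$ are pairwise coprime, so the squarefree monomials in the $y_i$ form a basis of $\kk[x_2,x_3]$. Hence $\kk[x_2,\ldots,x_n]$ is the direct sum of $\kk[x_4,\ldots,x_n]$, on which $\theta$ is trivial, and a free $\kk[\theta^{\pm1}]$-module which has $x_2$ as a basis element. Thus $\tau-1$ is injective, and $a_0:=[x_2]$ is not in its image. Finally, $a_0$ is the commutator of $[\pm x_2x_3]$ and $v_3$.
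\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
By Lemma~\ref{sat.lem} it remains to show that $X$ is an affine space if $\Aut(X)$ satisfies $\Phi_n$. By (S1) the field $K:=T\cup\{0\}$ is infinite and $V$ is of translation type. If $K$ is not algebraic over a finite field, then we are done by Theorem~\ref{gen.thm}. By Lemmas~\ref{irred.lem} and~\ref{char.lem} this covers the case $\Char\kk=0$.

Let $n\geq2$. By (S3), comparing the actions on $v$ gives an isomorphism between the fields $T_1\cup\{0\}$ and $K$. From now on we identify $K^*$ with $T_1$, so that $A$ is a $K$-vector space and $Kv\subset A\cap V$. If $n=2$, then (S4) shows that $t_0\in K^*$ has infinite order, and we are done again.

So we can assume that $n\geq3$ and that $K$ is an infinite algebraic extension of $\Fp$. Then $\Char\kk=p$. Note that a $K$-subspace of finite index of $A$ is equal to $A$. In particular, $A$ stabilizes all sheets of $X$. Let $\Gamma\subset A$ be the finite group generated by $a_1,\ldots,a_n$, so that $A=C(\Gamma)$.

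\ps
(a) \emph{A $\Ga$-action in $A$.} The element $a_0$ from (S5) is not a torsion element of the $K[\tau]$-module $A$. In fact, if $P(\tau)a_0=0$ with $P\neq0$, then we can assume that $P(1)\neq0$, because $\tau-1$ is injective, and this gives $a_0\in(\tau-1)A$. Replace $g$ by a power which stabilizes all sheets. Then $K[\tau^{\pm1}]a_0$ has infinite rank over $\Fp[\tau^{\pm1}]$, and so has its image in $\Aut(Z)$ for some sheet $Z$. In particular, $Ka_0$ acts nontrivially on $Z$. Every element of $Ka_0$ is the commutator of an element of $A$ and an element of $V$, because $T_1$ normalizes both groups. Hence $V$ acts nontrivially on $Z$, and so it acts faithfully, by Lemma~\ref{irred.lem}.

Apply Proposition~\ref{model.prop} to a free submodule of large rank. Together with Lemma~\ref{inv.lem}(2) it shows that the image of $A$ in $\Aut(Z)$ has an infinite generically unipotent subgroup which contains the image of $\Gamma$. Proposition~\ref{Ga.prop}, applied to its preimage in $A$, gives a nontrivial $\Ga$-action $\lambda$ which commutes with $\Gamma$ and is trivial outside an affine open set $X_f\subset Z$. Here $f$ is invariant under $\lambda$ and $\Gamma$. The image $U$ of $\lambda$ lies in $C(\Gamma)=A$.

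Let $0\neq u\in U$. All nonzero elements of $Ku$ are conjugate to $u$, so each of them is nontrivial on exactly one sheet. If $t\in T_1$ moved $Z$, then $u+tu$ would be nontrivial on two sheets. Hence $T_1$ stabilizes $Z$.

\ps
(b) \emph{We have $F^A=F^U$.} Put $R:=\OOO(X)^{U+\Gamma}$. For $h\in R$ the modification $h\cdot\lambda$ commutes with $\Gamma$, so its image lies in $A$. For $a\in A$ we therefore have $h\cdot\lambda=a^{-1}(h\cdot\lambda)a=(a^*h)\cdot\lambda$, which implies that $a^*h=h$ on $Z$. The group $U+\Gamma$ is generically unipotent on $Z$, and for $h\in\OOO(Z)$ and large $N$ the function $f^Nh$ extends by zero to $X$. So Lemma~\ref{inv.lem}(1) shows that $F^{U+\Gamma}$ is the field of fractions of $R|_Z$. Thus $F^A=F^{U+\Gamma}$.

The field $F^U$ is finite over $F^A$ and algebraically closed in $F$. So it is the algebraic closure of $F^A$ in $F$, and hence it is stable under $T_1$. The kernel of the action of $A$ on $F^U$ is then a $K$-subspace of finite index, and so $F^U=F^A=:F_0$.

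\ps
(c) \emph{The action of $Kv$.} As for every nontrivial $\Ga$-action, the algebra $F_0\OOO(Z)=F_0\OOO(X_f)$ is a polynomial ring $F_0[y]$, see \cite[Chapter~I, \S1]{Mi78}. Since $A$ has exponent $p$, we have $a^*y=y+c(a)$ with an additive map $c\colon A\to F_0$. For $t\in K^*=T_1$ the automorphism $\sigma_t:=(t^{-1})^*$ stabilizes $F_0$ and $F_0[y]$. So $\sigma_t(y)\in\alpha_t^{-1}y+F_0$ for some $\alpha_t\in F_0^*$, and we get
\[\tag{$*$}
c(ta)=\alpha_t\,\sigma_t(c(a))\quad\text{for all }a\in A.
\]
There is a nonzero polynomial $P$ over $F_0$ such that $c((h\cdot\lambda)(s))=P(hs)$ for $h\in R$ and $s\in\kk$. Let $\beta s^q$ be its leading term. As $P$ is additive, $q$ is a power of $p$. For $t\neq0,-1$ we have $c(a)+c(ta)=c((1+t)a)$. Putting $a=(h\cdot\lambda)(s)$ and comparing the coefficients of $s^q$ we find
$$
\beta\,h^q+\alpha_t\sigma_t(\beta)\,\sigma_t(h)^q=\alpha_{1+t}\sigma_{1+t}(\beta)\,\sigma_{1+t}(h)^q\quad\text{for all }h\in R|_Z.
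$$
This is a linear relation with nonzero coefficients between three multiplicative characters, so the three characters coincide. Hence $\sigma_t$ is trivial on $F_0$ for these $t$, and therefore for all $t\in K^*$. Now $(*)$ shows that $t\mapsto\alpha_t$ is an embedding of fields $K\to F_0$. Its image lies in $\kk$, because $K$ is algebraic over $\Fp$.

Thus $tv$ acts on $F_0[y]$ by $y\mapsto y+\alpha_tc(v)$, where $\alpha_t\in\kk$ and $c(v)\neq0$. It follows that $Kv$ acts locally finitely on the $\kk$-vector space $\OOO(Z)$, and that all its subgroups of finite index have the same invariant field $F_0$.

\ps
(d) Consider the conjugates of $Kv$ under the stabilizer of $Z$ in the normalizer of $V$. They generate $V$, by Lemma~\ref{irred.lem}. By (c), a finite sum $M$ of them acts locally finitely on $\OOO(Z)$, so it is generically unipotent. Moreover, all subgroups of finite index of $M$ have invariant field $F^M$, and so $F^M$ is algebraically closed in $F$. By Proposition~\ref{geom.prop}, $X$ is an affine space.
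\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The translations of $\An$ form a transitive commutative group, hence they are their own centralizer. So the claim follows from Theorem~\ref{thm1} with $K=\kk$ if $\kk\not\simeq\Fpbar$, and from Theorem~\ref{thm3} if $n\geq3$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Fields which are algebraic over a finite field}

It remains to prove Proposition~\ref{sharp.prop}. We use infinitely many successive conjugations, in the spirit of \name{Wright}'s commutative subgroups of $\Aut(\A^2)$ of unbounded degree \cite{Wr79}.

\begin{lem}\label{pairs.lem}
Let $K_0\subset\kk$ be a finite field. The $K_0$-linear automorphisms of the algebraic group $\Ga^2$ act transitively on the pairs of $K_0$-linearly independent points.
\end{lem}
\begin{proof}
Every $K_0$-linear map from a finite dimensional $K_0$-subspace of $\kk$ to $\kk$ is given by a $K_0$-linear polynomial. Fix $K_0$-linearly independent elements $c_1,c_2\in\kk$. After a $\kk$-linear change of coordinates, the first coordinates of a given pair are $K_0$-linearly independent. A $K_0$-linear automorphism $(x,y+P(x))$ then makes the second coordinates equal to $c_1,c_2$, and one of the form $(x+Q(y),y)$ moves the pair to $(0,c_1),(0,c_2)$.
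\end{proof}

\begin{proof}[Proof of Proposition~\ref{sharp.prop}]
If $K$ is finite, take $\kk=\mathbb C$. By \cite[Theorem~1.2]{Kr17} there is a smooth irreducible affine curve with automorphism group $\Aff_n(K)$, and this is a counterexample.

Let $K$ be infinite and $K\subset\kk=\Fpbar$. Fix $0\neq z_0\in\kk^2$ and an enumeration $z_1,z_2,\ldots$ of $\kk^2$. We construct finite fields $K_0\subset K_1\subset\cdots$ with union $K$ and ring homomorphisms $\rho_i\colon K\to\End(\Ga^2)$, each conjugate to scalar multiplication under an automorphism of $\Ga^2$, such that
$$
\rho_{i+1}|_{K_i}=\rho_i|_{K_i}\quad\text{and}\quad z_i\in\rho_i(K_i)z_0.
$$
Start with $K_0=\Fp$ and scalar multiplication $\rho_0$. Given $K_i$ and $\rho_i$, let $t$ be the first element of $K\setminus K_i$ in a fixed enumeration of $K$, and put $K_{i+1}:=K_i(t)$. If $z_{i+1}\in\rho_i(K_i)z_0$, put $\rho_{i+1}:=\rho_i$. Otherwise Lemma~\ref{pairs.lem} gives an automorphism $\psi$ which commutes with $\rho_i(K_i)$, fixes $z_0$, and maps $\rho_i(t)z_0$ to $z_{i+1}$. Then we put $\rho_{i+1}:=\psi\rho_i\psi^{-1}$.

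In the limit $K$ acts on $\Ga^2$ by algebraic endomorphisms, and $\kk^2=Kz_0$ is a one-dimensional $K$-vector space. Hence $\Aff_n(K)$ acts faithfully on $\A^{2n}=(\Ga^2)^n$ by automorphisms of the variety, and $K^n$ is the group of all translations.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
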